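# Return probabilities and spanning trees under stochastic domination

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fontes and Mathieu asked whether, for two stochastically ordered invariant random conductance fields on a Cayley graph, the larger field has the smaller expected return probability. We show that this holds if and only if the group is amenable. On every nonamenable Cayley graph it fails by an arbitrarily large factor, even for finitely dependent, uniformly elliptic conductances. We also answer Lyons's corresponding question for finite graphs in the negative, and determine the order of the largest possible violation. In contrast, we prove Lyons's conjecture that the normalized number of spanning trees is monotone under domination.

## 1. Introduction

An *environment* on a connected, locally finite graph is an assignment $w$ of positive weights to the edges. Its Laplacian is $\Delta_w f(x)=\sum_{y\sim x}w(xy)(f(x)-f(y))$. The walk that crosses each edge $e$ at rate $w(e)$ has return probability $p_t(x;w)=e^{-t\Delta_w}(x,x)$.

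For a finite connected graph $G$ with $|G|$ vertices, put $\bar p_t(G)=|G|^{-1}\operatorname{tr}e^{-t\Delta_G}$, and let $\tau(G)$ be the number of spanning trees. We say that $G$ *dominates* $H$, written $G\succcurlyeq H$, if uniform random vertices $X$ of $G$ and $Y$ of $H$ can be coupled so that the rooted graph $(H,Y)$ is always isomorphic to a rooted subgraph of $(G,X)$.

We settle three problems.

1. **The Fontes–Mathieu question** (see [L2, §4] and [L3, §2]). Let $w^+\ge w^-$ be random environments on a Cayley graph, each with an invariant law. Is
$$\mathbf E\,p_t(o;w^+)\le \mathbf E\,p_t(o;w^-)\quad\text{for all }t>0\,?\tag{FM}$$
2. **Lyons's question** [L2, §4]. Does $G\succcurlyeq H$ imply $\bar p_t(G)\le\bar p_t(H)$? A common generalization of problems 1 and 2 to unimodular networks is posed in [L3, §2].
3. **Lyons's conjecture** [L2, Conjecture 1.1]. If $G\succcurlyeq H$, then $\tau(G)^{1/|G|}\ge\tau(H)^{1/|H|}$.

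### Previous results

Benjamini and Schramm showed that $\bar p_t$ decreases in the weights on a fixed finite graph (see [HH, Theorem 3.1]). Inequality (FM) holds in the amenable case [FM]. Aldous and Lyons [AL, Theorem 5.1] proved it whenever the pair $(w^+,w^-)$ is *jointly* invariant, and Lyons [L3] extended this to percolation subgraphs. Mester [M] found a Cayley graph with ordered invariant processes that have no invariant monotone coupling, but his example does not decide (FM).

Lyons [L2] answered problem 2 positively when $H$ fractionally tiles $G$. He also showed that domination suffices if the exponential is replaced by a resolvent.

The conjecture is proved in [L2] when $G$ or $H$ is transitive, when $H$ fractionally tiles $G$ (a result of Kahn), and for large bounded-degree graphs with sufficiently different local statistics. Its analogue for infinite unimodular networks is proved in [L1].

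To my knowledge, all three problems were open in general.

### New results

**Theorem 1.** *Let $\Gamma$ be a nonamenable unimodular transitive graph, for example any Cayley graph of a finitely generated nonamenable group. Let $\kappa\ge1$ and $0<t_0\le t_1<\infty$. There are random environments $w^+,w^-$ on $\Gamma$ such that:*

* *each has an $\operatorname{Aut}(\Gamma)$-invariant, finitely dependent law and takes values in a finite subset of $(0,\infty)$;*
* *almost surely $w^+(e)\ge w^-(e)$ for every edge $e$;*
* *$\mathbf E\,p_t(o;w^+)>\kappa\,\mathbf E\,p_t(o;w^-)$ for all $t\in[t_0,t_1]$.*

**Corollary 2.** *For a Cayley graph of a finitely generated group, the following are equivalent.*

*(a) The group is amenable.*

*(b) Any two stochastically ordered invariant environments have an invariant monotone coupling.*

*(c) Inequality (FM) holds for any two stochastically ordered invariant environments.*

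Here (a)⇒(b) is [AL, Proposition 8.6], (b)⇒(c) is [AL, Theorem 5.1], and (c)⇒(a) follows from Theorem 1.

**Theorem 3.** *For $n\ge5$,*
$$\frac{n}{18\lceil 3\log n\rceil}\ \le\ \sup\frac{\bar p_t(G)}{\bar p_t(H)}\ \le\ \frac{2n}{1+\log n},$$
*where the supremum is over $t>0$ and over finite, connected, simple, unweighted graphs $G\succcurlyeq H$ with $|H|=n$.*

Thus problem 2 has a negative answer, for instance with $n=400$.

For a weighted graph, let $\tau(G)$ be the sum over spanning trees of the product of the edge weights. Write $H\le G$ if $H$ is a subgraph of $G$ and $w_H\le w_G$ on the edges of $H$.

**Theorem 4.** *There is an isomorphism-invariant function $\varphi(G,x)\ge0$ of finite, connected, rooted graphs with edge weights in $[1,\infty)$ such that*
$$\sum_{x\in V(G)}\varphi(G,x)=\log\tau(G),\qquad \varphi(H,x)\le\varphi(G,x)\ \text{ whenever }H\le G,\ x\in V(H).$$
*Consequently, for finite connected multigraphs, $G\succcurlyeq H$ implies $\tau(G)^{1/|G|}\ge\tau(H)^{1/|H|}$.*

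Section 2 proves Theorem 3. It shows the basic mechanism: adding edges can enlarge a trap without enlarging its exit, and a larger trap holds the walk longer. Sections 3–5 prove Theorem 1. Section 6 proves Theorem 4 and can be read independently.

## 2. Finite graphs: proof of Theorem 3

**Lower bound.** Put $k=\lfloor (n-1)/2\rfloor\ge n/3$ and $j=\lceil3\log n\rceil\ge3$.

Let $H$ be the tree consisting of a hub $h$ and $k$ paths $h,z_i,y_i$, with one extra leaf at $h$ if $n$ is even. To form $G$, start with a clique on $jn-k(j+1)\ge n$ vertices, one of which is called $h$. Join $h$ to new vertices $z_1,\dots,z_k$, and attach $j$ leaves to each $z_i$. Then $|G|=jn$.

Define a $j$-to-one map $\pi:V(G)\to V(H)$ as follows. Send the leaves at $z_i$ to $y_i$, send $z_i$ to $z_i$, and use the clique vertices to fill up the fibres. Then $(H,\pi(x))$ embeds in $(G,x)$ for every $x$. For clique vertices this holds because the clique has at least $n$ vertices. For the other vertices, use an embedding that fixes $h$ and all the $z_i$. Hence $G\succcurlyeq H$.

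Deleting the row and column of $h$ from $\Delta_H$ leaves $k$ blocks $\begin{pmatrix}2&-1\\-1&1\end{pmatrix}$ and possibly a block $(1)$. By interlacing, every nonzero eigenvalue of $\Delta_H$ is at least $(3-\sqrt5)/2>1/3$. At time $t=j$ we therefore have
$$\bar p_t(H)\le 1/n+e^{-j/3}\le 2/n.$$

Let $f_i$ be the $\ell^2$-normalized indicator of the set consisting of $z_i$ and its leaves in $G$. The $f_i$ are orthonormal, and $\langle\Delta_Gf_i,f_i\rangle=1/(j+1)$. Jensen's inequality for their spectral measures gives
$$\bar p_t(G)\ge\frac1{jn}\sum_{i=1}^k\langle e^{-t\Delta_G}f_i,f_i\rangle\ge\frac{k}{ejn}\ge\frac1{9j}.$$
The ratio is therefore at least $n/(18j)$.

**Upper bound.** If $H$ is a subgraph of $G$, then $\Delta_G\ge\Delta_H\oplus0$. Hence $(1+t\Delta_G)^{-1}(x,x)\le(1+t\Delta_H)^{-1}(x,x)$ for $x\in V(H)$. Averaging over the coupling, as in [L2], shows that $G\succcurlyeq H$ implies
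$$\bar p_t(G)\le|G|^{-1}\operatorname{tr}(1+t\Delta_G)^{-1}\le n^{-1}\operatorname{tr}(1+t\Delta_H)^{-1}.$$
For $u\ge0$ we have $(1+u)^{-1}\le(1+ne^{-u})/(1+\log n)$. This is clear for $u\ge\log n$, and for smaller $u$ it holds because $e^u/(1+u)$ is increasing. Since $n\bar p_t(H)\ge1$,
$$\bar p_t(G)\le\frac{1+n\bar p_t(H)}{1+\log n}\le\frac{2n}{1+\log n}\,\bar p_t(H).\qquad\square$$

## 3. Environments with dilute defects

In Sections 3–5, $\Gamma=(V,E)$ is as in Theorem 1. It has degree $D$, graph distance $d$, and balls $B(x,u)$ of size $\beta(u)\le D^{u+1}$. Write $\partial A$ for the edge boundary of $A\subset V$. Fix $\iota>0$ such that $|\partial A|\ge\iota|A|$ for all finite $A$. Then $\beta(r)\ge(1+\iota/D)^r$ for integers $r\ge0$.

Unimodularity is used only through the mass-transport principle [LP, Chapter 8]: $\sum_xf(x,o)=\sum_xf(o,x)$ for every diagonally invariant $f\ge0$.

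**Outline.** Both environments will have huge weights except near a sparse Poisson collection of defects. The defects of $w^+$ are *dumbbells*, which the walk leaves at rate $\lambda$. A defect of $w^-$ is a *star*, the minimum of $k$ dumbbells that share one end. The walk cannot leave the centre of a star, but it leaves each arm at rate at least $(1+c)\lambda$. Nonamenability lets us match the dumbbells to distinct stars below them, although dumbbells have about $k/4$ times the density of stars. We then compare $\frac k4e^{-\lambda t}$ with $1+ke^{-(1+c)\lambda t}$.

Coupling invariant processes through a non-invariant matching is an idea of Lalley and Mester on trees; see [M].

### Infinite weights

A *generalized environment* is a function $w:E\to[0,\infty]$ whose finite values are bounded. Its *clusters* are the components of the graph $(V,\{e:w(e)=\infty\})$. A finite cluster $W$ is a *trap* if every edge of positive weight in $\partial W$ leads to an infinite cluster. The *rate* of a trap is
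$$\lambda(W)=|W|^{-1}\sum_{e\in\partial W}w(e).$$
Let $w_N=\min(w,N)+1/N$, which is an ordinary environment.

**Lemma 5.** *For $t>0$, the limit $p_t(x;w):=\lim_{N\to\infty}p_t(x;w_N)$ exists. It equals $0$ if the cluster of $x$ is infinite, and $e^{-t\lambda(W)}/|W|$ if $x$ lies in a trap $W$.*

*Proof.* The term $1/N$ changes the Laplacian by at most $2D/N$ in norm, and hence changes $p_t$ by at most $2Dt/N$. We may ignore it.

For large $N$, the Laplacian of $\min(w,N)$ is $S+NT$. Here $S$ is the Laplacian of the finite weights, and $T$ is the Laplacian with unit weights on $\{w=\infty\}$. Let $Q$ be the orthogonal projection onto $\ker T$, the closed span of the indicators of the finite clusters.

The positive operators $\mathcal R_N=(1+S+NT)^{-1}$ decrease, so they converge strongly to some $\mathcal R$. We have
$$T\mathcal R_N=N^{-1}\bigl(1-(1+S)\mathcal R_N\bigr)\to0,\qquad Q(1+S)\mathcal R_N=Q.$$
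Thus $\mathcal R$ has range in $\ker T$ and equals $(1+QSQ)^{-1}Q$. Apply the continuous function $u\mapsto e^{-t(1/u-1)}$ on $[0,1]$, with value $0$ at $0$. This gives $e^{-t(S+NT)}\to e^{-tQSQ}Q$ strongly.

If the cluster of $x$ is infinite, then $Q\mathbf 1_x=0$. If it is a trap $W$, then $Q\mathbf 1_x=\mathbf 1_W/|W|$ and $QS\mathbf 1_W=\lambda(W)\mathbf 1_W$. $\square$

### The low-density expansion

A *defect* is a generalized environment $a$ that is finite on only finitely many edges and whose finite clusters are all traps. Put
$$Z_t(a)=\sum_{x\in V}p_t(x;a)=\sum_{W\text{ a trap of }a}e^{-t\lambda(W)}.$$

Let $(\mu_x)_{x\in V}$ be an $\operatorname{Aut}(\Gamma)$-equivariant family of finite, finitely supported measures on defects. For $s>0$, let $\Pi_x$ be independent Poisson processes with intensities $s\mu_x$. We say that the points of $\Pi_x$ are *anchored* at $x$. Let $w^{\mu,s}$ be the pointwise minimum of all these defects. It is invariant and finitely dependent, and takes finitely many values.

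**Lemma 6.** *As $s\downarrow0$, uniformly in $t>0$,*
$$\mathbf E\,p_t(o;w^{\mu,s})=s\int Z_t\,d\mu_o+O(s^2).$$

*Proof.* Write $w=w^{\mu,s}$. Choose $m$ and $R$ so that every defect in the support of $\mu_x$ has at most $m$ edges of finite weight, and so that these edges and all its traps lie in $B(x,R)$.

If a given set $W$ of $n$ vertices is a cluster of $w$, then at least $\iota n/m$ defects are anchored within distance $R$ of $W$. The number of such defects is Poisson with mean at most $sn\beta(R)\|\mu_o\|$. By the Chernoff bound, the probability is at most $(Cs)^{\iota n/m}$, with $C$ independent of $n$ and $s$.

A given vertex lies in at most $D^{2n}$ connected sets of size $n$. Fix an integer $n_0\ge\max(2m/\iota,\beta(R))$. Summing over $n>n_0$, the probability that a finite cluster of size greater than $n_0$ meets $B(o,2R)$ is $O(s^2)$.

Let $X$ be the number of defects anchored in $B(o,3R+n_0)$. Let $\mathcal B$ be the union of the preceding event and $\{X\ge2\}$. Then $\mathbf P(\mathcal B)=O(s^2)$. Put
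$$Y=\sum_x\sum_{a\in\Pi_x}p_t(o;a).$$

We claim that $p_t(o;w)=Y$ off $\mathcal B$. Let $a$ be the unique defect counted by $X$, or let $a\equiv\infty$ if $X=0$. Then $Y=p_t(o;a)$, and $w=a$ on all edges incident to $B(o,2R+n_0)$. In both $w$ and $a$, every finite cluster meeting $B(o,2R)$ has at most $n_0$ vertices. So these finite clusters are the same for $w$ and $a$. If $o$ lies in a trap $W$ of $a$, then all edges of $\partial W$ lie in $B(o,2R)$, so $W$ is a trap of $w$ with the same rate. Otherwise the cluster of $o$ is infinite in both. Lemma 5 now gives the claim.

Since $0\le Y\le X\le1+X(X-1)$, we have $\mathbf E[Y;\mathcal B]=O(s^2)$. Thus $\mathbf E\,p_t(o;w)=\mathbf EY+O(s^2)$. Finally, mass transport gives
$$\mathbf EY=s\sum_x\int p_t(o;a)\,d\mu_x(a)=s\sum_x\int p_t(x;a)\,d\mu_o(a)=s\int Z_t\,d\mu_o.\qquad\square$$

## 4. Dumbbells and stars

Put $c=1/(3+3D/\iota)$. Choose $\lambda>0$, and then an integer $k$, such that
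$$e^{-c\lambda t_0}\le\frac1{32\kappa},\qquad k\ge32\kappa e^{\lambda t_1}.\tag{1}$$
The integer $r$ below is taken sufficiently large in terms of $\Gamma$ and $k$. The constants $c_1,c_2,\rho$ depend only on $\Gamma$.

We use Cheeger's inequality [LP, Theorem 6.7] in the following form. Suppose a graph has degrees at most $D$ and satisfies $|\partial A|\ge\frac\iota2|A|$ for all finite $A$. Then its simple random walk operator has norm at most
$$\rho:=\sqrt{1-(\iota/2D)^2}<1$$
on the degree-weighted $\ell^2$ space. Its $n$-step transition probabilities are therefore at most $\sqrt D\rho^n$. On $\Gamma$ itself they are at most $\rho^n$.

For finite $A\subset V$, let $\overline A$ be the union of $A$ and the finite components of $\Gamma-A$. This operation is monotone in $A$, and $\overline A$ is finite. Since $\partial(\overline A\setminus A)\subset\partial A$,
$$|\overline A|\le(1+D/\iota)|A|.\tag{2}$$

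### Cores

We first enlarge balls so that their complements are uniformly nonamenable. The construction is a variant of the isolated cores of Virág [V].

**Lemma 7.** *There is an equivariant family of connected sets $C_x$, with $B(x,r)\subset C_x\subset B(x,c_1r)$, such that every finite set $W$ in $\Gamma-C_x$ has at least $\frac\iota2|W|$ boundary edges in $\Gamma-C_x$.*

*Proof.* Let $J(A)=|\partial A|-\frac\iota2|A|$, so that $J(A)\ge\frac\iota2|A|$. Among finite sets containing $B(x,r)$, the minimum of $J$ is attained, and every minimizer has size at most $2D\beta(r)/\iota$. As $J$ is submodular, the union of two minimizers is a minimizer. Let $C_x$ be the largest one. It is connected, because deleting a component that misses the ball would decrease $J$.

For finite $W$ disjoint from $C_x$, the inequality $J(C_x\cup W)\ge J(C_x)$ gives the asserted boundary estimate.

For integers $u\ge r$, let $A_u=C_x\setminus B(x,u)$, and let $e_u$ be the number of edges between $A_u$ and $C_x\setminus A_u$. Minimality gives
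$$0\ge J(C_x)-J(C_x\setminus A_u)=J(A_u)-2e_u\ge\tfrac\iota2|A_u|-2D\bigl(|A_u|-|A_{u+1}|\bigr).$$
So $|A_{u+1}|\le(1-\iota/4D)|A_u|$. Since $|A_r|\le2D^{r+2}/\iota$, the set $A_u$ is empty for some $u\le c_1r$. $\square$

Put $M=|C_x|$ and $L=r^4$. For large $r$ we have $L\le M\le D^{c_1r+1}$.

Simple random walk on $\Gamma-C_x$ started at $v$ has infinite range almost surely. It visits $u$ with probability at most $c_2\rho^{d(u,v)}$, where $c_2=\sqrt D/(1-\rho)$. Hence, for $v\notin C_x$ and finite $S\subset V$,
$$c_2\sum_{u\in S}\rho^{d(u,v)}<1\quad\Longrightarrow\quad v\notin\overline{C_x\cup S}.\tag{3}$$

### Dumbbells

From now on, a *walk* is a nearest-neighbour sequence $\omega=(\omega_0,\dots,\omega_L)$. Its reversal is $\check\omega$. A walk is *long* if $d(\omega_0,\omega_L)\ge r^3$.

Let $\omega$ be a long walk from $x$ to $y$. The sets $C_x$ and $C_y$ are disjoint and nonadjacent. Consider the subgraph induced by the vertices of $\omega$ outside $C_x\cup C_y$. Let $\gamma=\gamma(\omega)$ be the union of those of its components that are adjacent to both $C_x$ and $C_y$. Put
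$$K=K(\omega)=\overline{C_x\cup\gamma\cup C_y}.$$
Let $F=F(\omega)$ be the set of edges joining $K\setminus(C_x\cup C_y)$ to $V\setminus K$. These definitions are equivariant and are unchanged by reversing $\omega$.

**Lemma 8.** *The sets $K$ and $K\setminus C_x$ are connected, $|K|\le M/c$, and $F\ne\emptyset$.*

*Proof.* Consider the part of $\omega$ strictly between its first visit to $C_y$ and its last earlier visit to $C_x$. This segment lies in $\gamma$. Hence $\gamma\cup C_y$ is connected and adjacent to $C_x$. Every finite component of $\Gamma-(C_x\cup\gamma\cup C_y)$ is adjacent to $\gamma\cup C_y$, because $\Gamma-C_x$ has no finite component. This proves both connectivity statements.

The size bound follows from (2) and $|\gamma|\le L\le M$.

The segment above contains a vertex $v$ with $d(v,y)=r^2$. For large $r$ we have $c_2M\rho^{r^2-c_1r}<1$. By (3) with $S=C_y$, some infinite self-avoiding path from $v$ avoids $C_x\cup C_y$. It first leaves $K$ through an edge of $F$. $\square$

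Define the *dumbbell* of $\omega$ by
$$a_\omega(e)=\begin{cases}\lambda|K|/|F|,&e\in F,\\ 0,&e\in\partial K\setminus F,\\ \infty,&\text{otherwise.}\end{cases}$$
Its only finite cluster is $K$, which is a trap of rate $\lambda$. Thus $a_\omega$ is a defect, and
$$a_\omega=a_{\check\omega},\qquad Z_t(a_\omega)=e^{-\lambda t}.\tag{4}$$

### Stars

Two walks $\omega,\omega'$ from the same vertex are *separated* if:

* $d(\omega_i,\omega'_j)>3\sqrt r$ for all $i,j\ge r$; and
* the final vertex of each is at distance greater than $3r^2$ from every vertex of the other.

A *star at $x$* is an ordered $k$-tuple $\sigma=(\omega^1,\dots,\omega^k)$ of pairwise separated long walks from $x$. Put $b_\sigma=\min_i a_{\omega^i}$.

**Lemma 9.** *For every star $\sigma$, the function $b_\sigma$ is a defect, and $Z_t(b_\sigma)\le1+ke^{-(1+c)\lambda t}$.*

*Proof.* Let $y_i$ be the final vertex of $\omega^i$, and let $\gamma_i,K_i,F_i$ be the sets associated with $\omega^i$. Put $S_i=\gamma_i\cup C_{y_i}$ and
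$$T_i=\{v: d(v,\gamma_i)\le\sqrt r\ \text{ or }\ d(v,y_i)\le r^2\}\supset S_i.$$
The vertices of $\gamma_i$ lie outside $B(x,r)$, so $\omega^i$ visits them after time $r$. Separation therefore implies that the $T_i$ are pairwise disjoint and nonadjacent.

Let $U=\overline{C_x\cup S_1\cup\dots\cup S_k}$, which contains every $K_i$. For large $r$,
$$c_2k\bigl(L\rho^{\sqrt r}+M\rho^{r^2-c_1r}\bigr)<1,$$
so (3) gives $U\setminus C_x\subset\bigcup_iT_i$. Thus every connected subset of $U\setminus C_x$ lies in a single $T_i$. This has two consequences.

First, the connected set $A_i=K_i\setminus C_x$ lies in $T_i$. Hence the $A_i$ are pairwise disjoint and nonadjacent.

Second, each finite component of $\Gamma-(C_x\cup\bigcup_jS_j)$ lies in some $T_i$. Its outside neighbours then all belong to $C_x\cup S_i$, so it is contained in $K_i$. It follows that $U$ is the disjoint union of $C_x,A_1,\dots,A_k$. By the definition of $U$, all components of $\Gamma-U$ are infinite.

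We can now read off $b_\sigma$.

* Since $k\ge2$, each edge of $\partial C_x$ lies in $\partial K_j\setminus F_j$ for some $j$. It has weight $0$.
* Each edge of $\partial A_i\setminus\partial C_x$ leads outside $U$ and has the same weight as in $a_{\omega^i}$. These edges include all of $F_i$.
* All other edges have infinite weight.

So the finite clusters are $C_x,A_1,\dots,A_k$, and all are traps. The rate of $C_x$ is $0$. By Lemma 8, the rate of $A_i$ is
$$\frac{\lambda|K_i|}{|K_i|-M}\ge\Bigl(1+\frac M{|K_i|}\Bigr)\lambda\ge(1+c)\lambda.\qquad\square$$

## 5. The coupling and the proof of Theorem 1

Define two equivariant families of measures on defects:
$$\mu_x^+=\frac k4\,D^{-L}\sum_{\omega\text{ long, from }x}\delta_{a_\omega},\qquad \mu_x^-=D^{-kL}\sum_{\sigma\text{ a star at }x}\delta_{b_\sigma}.$$

**Lemma 10.** *If $r$ is large, then $\mu_o^+$ has mass at least $k/8$, and for every $s>0$ there is a coupling with $w^{\mu^+,s}\ge w^{\mu^-,s}$.*

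*Proof.* **Step 1: a non-invariant orientation of walks.** Let $P$ be the simple random walk operator of $\Gamma$. Fix a strictly positive $f\in\ell^2(V)$, and set
$$h=\sum_{n\ge0}(2\rho^L)^{-n}P^{Ln}f.$$
The series converges in $\ell^2$. We have $h>0$ and $P^Lh\le2\rho^Lh$.

Call a walk *ascending* if $h(\omega_L)\ge h(\omega_0)$. For every $\omega$, at least one of $\omega,\check\omega$ is ascending. On the other hand, by Markov's inequality, a uniformly random walk from any given vertex is ascending with probability at most $2\rho^L$.

**Step 2: completing a walk to a star.** Fix a long walk $\omega$ from $x$, and let $\omega'$ be a uniformly random walk from $x$. Since $\mathbf P(\omega'_j\in S)\le\rho^j|S|$, we have the following bounds.

| Event | Probability at most |
|---|---|
| $\omega'$ is ascending | $2\rho^L$ |
| $\omega'$ is not long | $\rho^L\beta(r^3)$ |
| $d(\omega_i,\omega'_j)\le3\sqrt r$ for some $i,j\ge r$ | $L^2\rho^r\beta(3\sqrt r)$ |
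| $d(\omega_i,\omega'_L)\le3r^2$ for some $i$ | $(L+1)\rho^L\beta(3r^2)$ |
| $d(\omega_L,\omega'_j)\le3r^2$ for some $j$ | $(L+1)\rho^{r^3-3r^2}\beta(3r^2)$ |

The last line uses that $\omega$ is long, which forces $j\ge r^3-3r^2$. Let $\eta$ be the sum of the five bounds. Since $L=r^4$ and $\beta(u)\le D^{u+1}$, we have $\eta\to0$ as $r\to\infty$. Take $r$ so large that $k^2\eta\le1/2$. The second line then shows that $\mu_o^+$ has mass at least $k/8$.

Starting from $\omega$, sample $k-1$ independent uniformly random walks from $x$, one at a time. Apply the table to each new walk against each earlier one, up to the first failure. With probability at least $1-k^2\eta\ge1/2$, the $k$ walks form a star and none of the $k-1$ new walks is ascending.

For a long ascending walk $\omega$, let $\mathcal S(\omega)$ be the set of stars that have exactly one ascending coordinate, that coordinate being $\omega$. These sets are disjoint for distinct $\omega$. There are $k$ possible positions for $\omega$, so
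$$D^{-kL}|\mathcal S(\omega)|\ge\tfrac k2D^{-L}.\tag{5}$$

**Step 3: the coupling.** From each pair $\{\omega,\check\omega\}$ of long walks, choose one ascending representative. Since $a_\omega=a_{\check\omega}$, the field $w^{\mu^+,s}$ can be generated by independent Poisson numbers of copies of $a_\omega$, with mean $s\frac k2D^{-L}$ for each representative $\omega$.

Generate $w^{\mu^-,s}$ from independent Poisson numbers of copies of the stars, each with mean $sD^{-kL}$. For each representative $\omega$, thin the sampled stars in $\mathcal S(\omega)$ independently, so that the number retained has mean exactly $s\frac k2D^{-L}$. This is possible by (5). Replace each retained star by $a_\omega$, and discard all other stars.

The resulting counts are independent Poisson variables, because the sets $\mathcal S(\omega)$ are disjoint. So the resulting field has the law of $w^{\mu^+,s}$. Since $a_\omega\ge b_\sigma$ for $\sigma\in\mathcal S(\omega)$, neither replacing nor discarding a star decreases any weight. $\square$

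**Proof of Theorem 1.** Fix $r$ large enough for Lemmas 8–10, and let $t\in[t_0,t_1]$. By (4), Lemma 10, Lemma 9 and (1),
$$\int Z_t\,d\mu_o^+\ge\frac k8e^{-\lambda t},\qquad\int Z_t\,d\mu_o^-\le1+ke^{-(1+c)\lambda t}\le\frac k{16\kappa}e^{-\lambda t}.$$
Lemma 6 gives, uniformly on $[t_0,t_1]$,
$$\mathbf E\,p_t(o;w^{\mu^+,s})-\kappa\,\mathbf E\,p_t(o;w^{\mu^-,s})\ge s\,\frac k{16}e^{-\lambda t_1}-O(s^2).$$
Fix $s>0$ for which the right side is positive. Couple the two fields by Lemma 10, and set
$$w^\pm=\min(w^{\mu^\pm,s},N)+1/N.$$
These environments have the first two properties in the theorem.

By Lemma 5 and bounded convergence, $\mathbf E\,p_t(o;w^\pm)\to\mathbf E\,p_t(o;w^{\mu^\pm,s})$ as $N\to\infty$. The convergence is uniform on $[t_0,t_1]$, because the spectral theorem gives $|\partial_tp_t(o;w^\pm)|\le1/t$ for every $N$. So the third property holds for large $N$. $\square$

## 6. Spanning trees: proof of Theorem 4

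We encode $\tau(G)$ as the inverse determinant of a Euclidean lattice and optimize over its sublattices. The key inequality (8) is a two-norm version of the covolume inequality of Stuhler [St] and Grayson [G]. We then average over orderings of the vertices. This is the Shapley value [Sh], used as in Sprumont's population monotonic allocations [Sp].

All graphs in this section are finite and connected, with edge weights at least $1$.

### The lattice

Let $\mathcal V_G$ be the space of real functions on $V(G)$ with sum zero, with the Euclidean norm
$$\|a\|_G^2=\langle a,\Delta_G^{-1}a\rangle=\sup_{f:V(G)\to\mathbb R}\bigl(2\langle a,f\rangle-\langle\Delta_Gf,f\rangle\bigr).$$
The variational formula gives three facts.

* **(N1)** If $H\le G$ and $a\in\mathcal V_H$ is extended by zero, then $\|a\|_G\le\|a\|_H$.
* **(N2)** If $xy$ is an edge, then $\|\mathbf 1_x-\mathbf 1_y\|_G^2\le1/w(xy)\le1$.
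* **(N3)** Fix a vertex $z$. The vectors $\mathbf 1_x-\mathbf 1_z$, $x\ne z$, form a $\mathbb Z$-basis of the integer points of $\mathcal V_G$. Their Gram matrix is the inverse of the matrix obtained from $\Delta_G$ by deleting row and column $z$. By the matrix-tree theorem, the Gram determinant is $1/\tau(G)$.

Call a subspace $U\subset\mathcal V_G$ *rational* if it is spanned by its group $U_{\mathbb Z}$ of integer points. Sums and intersections of rational subspaces are rational. Define
$$\ell_G(U)=-\log\det\bigl(\text{Gram matrix of a }\mathbb Z\text{-basis of }U_{\mathbb Z}\bigr),\qquad\ell_G(\{0\})=0.$$
This does not depend on the basis. By (N3), $\ell_G(\mathcal V_G)=\log\tau(G)$.

Let $U$ be rational, and let $a_1,\dots,a_m\in\mathcal V_G$ be integer vectors that are linearly independent modulo $U$. Write $E_i=\operatorname{span}(a_1,\dots,a_i)$. Gram–Schmidt orthogonalization gives
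$$\ell_G(U+E_m)-\ell_G(U)\ge-2\sum_{i=1}^m\log\operatorname{dist}_G(a_i,U+E_{i-1}).\tag{6}$$
Indeed, $U_{\mathbb Z}$ and the $a_i$ generate a subgroup of some finite index $q$ in $(U+E_m)_{\mathbb Z}$, and the left side exceeds the right side by $2\log q$. In particular, equality holds when $q=1$.

**Lemma 11.** *For every rational $U\subset\mathcal V_G$,*
$$\ell_G(U)\le\log\tau(G).\tag{7}$$
*If $H\le G$, and $U\subset\mathcal V_H$ and $W\subset\mathcal V_G$ are rational, then*
$$\ell_H(U)+\ell_G(W)\le\ell_H(U\cap W)+\ell_G(U+W).\tag{8}$$

*Proof.* The edge vectors $\mathbf 1_x-\mathbf 1_y$ span $\mathcal V_G$. Choose among them a basis $a_1,\dots,a_m$ modulo $U$. By (N2), every distance in (6) is at most $1$. This proves (7).

For (8), note that $U_{\mathbb Z}/(U\cap W)_{\mathbb Z}$ is finitely generated and torsion-free, hence free. Lift a basis of it to $a_1,\dots,a_m\in U_{\mathbb Z}$. These vectors are linearly independent modulo $W$, and $W+E_m=U+W$. Use the equality case of (6) in $H$, then (N1), then (6) in $G$:
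$$\begin{aligned}\ell_H(U)-\ell_H(U\cap W)&=-2\sum_i\log\operatorname{dist}_H\bigl(a_i,(U\cap W)+E_{i-1}\bigr)\\&\le-2\sum_i\log\operatorname{dist}_G(a_i,W+E_{i-1})\\&\le\ell_G(U+W)-\ell_G(W).\qquad\square\end{aligned}$$

### The allocation

For $S\subset V(G)$, define
$$v_G(S)=\sup\{\ell_G(U):U\subset\mathcal V_G\text{ is rational and all its vectors are supported in }S\}.$$
This function is increasing in $S$, and $v_G(\emptyset)=0$. By (7), it is finite and $v_G(V(G))=\log\tau(G)$.

Let $H\le G$, $x\in V(H)$ and $S\subset V(G)\setminus\{x\}$. Put $S'=S\cap V(H)$. We claim that
$$v_H(S'\cup\{x\})-v_H(S')\le v_G(S\cup\{x\})-v_G(S).\tag{9}$$
Take a rational $U\subset\mathcal V_H$ supported in $S'\cup\{x\}$ and a rational $W\subset\mathcal V_G$ supported in $S$. Then $U\cap W$ is supported in $S'$, and $U+W$ is supported in $S\cup\{x\}$. So (8) gives
$$\ell_H(U)+\ell_G(W)\le v_H(S')+v_G(S\cup\{x\}).$$
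Taking suprema over $U$ and $W$ proves (9).

Now order $V(G)$ uniformly at random, and let $S_x$ be the set of vertices preceding $x$. Define
$$\varphi(G,x)=\mathbf E\bigl[v_G(S_x\cup\{x\})-v_G(S_x)\bigr]\ge0.$$
This is invariant under rooted isomorphisms. For each ordering the increments telescope, so $\sum_x\varphi(G,x)=\log\tau(G)$. A uniform ordering of $V(G)$ induces a uniform ordering of $V(H)$, so (9) gives $\varphi(H,x)\le\varphi(G,x)$.

Finally, regard a multigraph as a graph with positive integer weights, ignoring loops. If the coupling $(X,Y)$ witnesses $G\succcurlyeq H$, then
$$\frac{\log\tau(H)}{|H|}=\mathbf E\,\varphi(H,Y)\le\mathbf E\,\varphi(G,X)=\frac{\log\tau(G)}{|G|}.\qquad\square$$

The same argument shows that $\mathbf E[\log\tau(G)/|G|]$ is monotone under stochastic domination of uniformly rooted *random* finite connected graphs.

## References

[AL] D. Aldous and R. Lyons, Processes on unimodular random networks, *Electron. J. Probab.* 12 (2007).

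[FM] L. R. G. Fontes and P. Mathieu, On symmetric random walks with random conductances on $\mathbb Z^d$, *Probab. Theory Related Fields* 134 (2006).

[G] D. Grayson, Reduction theory using semistability, *Comment. Math. Helv.* 59 (1984).

[HH] D. Heicklen and C. Hoffman, Return probabilities of a simple random walk on percolation clusters, *Electron. J. Probab.* 10 (2005).

[L1] R. Lyons, Identities and inequalities for tree entropy, *Combin. Probab. Comput.* 19 (2010); arXiv:0712.3035.

[L2] R. Lyons, Comparing graphs of different sizes, *Combin. Probab. Comput.* 26 (2017); arXiv:1602.06995.

[L3] R. Lyons, Monotonicity of average return probabilities for random walks in random environments, *Contemp. Math.* 719 (2018), 1–9; arXiv:1705.07451.

[LP] R. Lyons and Y. Peres, *Probability on Trees and Networks*, Cambridge University Press, 2016.

[M] P. Mester, Invariant monotone coupling need not exist, *Ann. Probab.* 41 (2013), 1180–1190.

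[Sh] L. S. Shapley, A value for $n$-person games, in *Contributions to the Theory of Games II*, Princeton University Press, 1953.

[Sp] Y. Sprumont, Population monotonic allocation schemes for cooperative games with transferable utility, *Games Econom. Behav.* 2 (1990).

[St] U. Stuhler, Eine Bemerkung zur Reduktionstheorie quadratischer Formen, *Arch. Math.* 27 (1976).

[V] B. Virág, Anchored expansion and random walk, *Geom. Funct. Anal.* 10 (2000).
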